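\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Additive twists of automorphic $L$-series]
{Additive twists of automorphic $L$-series:\\
analytic continuation and natural boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the maximal domain of meromorphy of the additive twist
$\sum b(n)e^{2\pi in\theta}n^{-s}$ of the $L$-series of a holomorphic or Maass
automorphic form, for every real $\theta$. As a rule such a series has a natural
boundary, which we locate explicitly. In particular, the twists of a modular cusp
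form, the Estermann series and the Dirichlet series of quadratic Weyl sums continue
to the whole plane only when $\theta$ is rational or a quadratic irrational.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Dirichlet series with an oscillating factor have been studied since the nineteenth
century. Lipschitz and Lerch considered the series $\sum e(n\theta)n^{-s}$, where
$e(x)=e^{2\pi ix}$. It defines an entire function for every real $\theta\notin\ZZ$,
whatever the arithmetic nature of $\theta$. A finer dependence on the parameter was
found by Hecke \cite{He}, who showed that $\sum(\{n\theta\}-\frac12)n^{-s}$ is
meromorphic in the plane when $\theta$ is a quadratic irrational. Hardy and
Littlewood \cite{HL2,HL3} proved that Hecke's series has a natural boundary if the
irrationality exponent of $\theta$ exceeds $2$, and they conjectured that for this
series the quadratic irrationals are the only irrational exceptions.

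The analogue of the Lerch series in degree two is the additive, or linear, twist
\begin{equation}
L(s,\theta)=\sum_{n=1}^\infty \frac{b(n)e(n\theta)}{n^s},
\label{L}\end{equation}
where $b(n)$ are the normalized Fourier coefficients of an automorphic form. For
rational $\theta$ its continuation is classical, and for the divisor function it is
due to Estermann \cite{Es}. Rational twists underlie the Voronoi summation formula,
and they remain a basic tool in the theory of $L$-functions, see, e.g.,
\cite{BDL,KP2}. Much less is known at irrational points. Wilton's estimate \cite{Wi}
shows that the series attached to a holomorphic cusp form converges for $\re s>1/2$.
Voronin \cite{Vo} continued to the whole plane certain twists, at quadratic
irrationals, of holomorphic forms for $SL_2(\ZZ)$. Kaczorowski and Perelli
\cite{KP1} extended his result to functions of degree two in the extended Selberg
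class.

These results leave open whether \eqref{L} can be continued past the critical line
for any other irrational $\theta$. To our knowledge, this has not been decided even
for Ramanujan's $\tau$-function and $\theta=\sqrt[3]{2}$. In this paper we answer the
question for all real $\theta$ and all automorphic forms of real weight, cuspidal or
not, on a Fuchsian group of finite covolume. The series \eqref{L} is meromorphic in
the plane exactly when $\theta$ is a parabolic or hyperbolic fixed point of the group.
For every other $\theta$ a vertical line is its natural boundary. For cusp forms this
is always the line $\re s=1/2$. For the Estermann series it is $\re s=1-1/\mu$, where
$\mu$ is the irrationality exponent of $\theta$. The general formula is given in
Theorem 8.

The proof combines three known ideas. Smoothed exponential sums are treated as values
of an automorphic function along a geodesic, as in Marklof's work on theta sums
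\cite{Ma} (see also \cite{MS}). Analytic continuation is tested on limits of
translates of these sums, which is the method of Agmon \cite{Ag} and of Breuer and
Simon \cite{BS}. Finally, we produce two such limits that are asymptotic to each
other, by an argument familiar from expansive dynamics \cite{BW}.

\section{Automorphic forms and their twisted sums}

Let $z=x+iy$ be the coordinate on the upper half-plane $\HH$, and fix a real weight
$k$. In order to treat all multiplier systems together, we use the universal covering
group $G$ of $SL_2(\RR)$. An element $g\in G$ is a matrix with lower row $(c,d)$
together with a continuous branch $\vartheta_g(z)$ of $\arg(cz+d)$. The group acts on
functions from the right by
$$
(u|g)(z)=e^{-ik\vartheta_g(z)}u(gz).
$$
Denote by $N_x$, $\bar N_v$, $A_y$ the one-parameter subgroups of $G$ which send $z$
to $z+x$, $z/(vz+1)$, $yz$, respectively. They satisfy
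\begin{equation}
N_xA_y=A_yN_{x/y},\qquad \bar N_vA_y=A_y\bar N_{vy}.
\label{comm}\end{equation}
We put $B=\{A_yN_x: y>0,\ x\in\RR\}$.

Let $\Gamma\subset G$ be the full preimage of a Fuchsian group of finite covolume, and
assume that $N_1\in\Gamma$. We recall some standard facts, see \cite{Br,Iw}. The cusps
of $\Gamma$ fall into finitely many orbits. For each cusp $r$ choose $\kappa_r\in G$
such that $\kappa_r\infty=r$ and $\kappa_rN_1\kappa_r^{-1}$ generates the stabilizer
of $r$ in $\Gamma$ modulo the centre. We require $\kappa_r\in\Gamma\kappa_{r'}$ for
equivalent cusps $r,r'$. Put $Y_r(z)=\im\kappa_r^{-1}z$, so that
$$
Y_r(z)=\frac{y}{c_r^2|z-r|^2},\qquad r\neq\infty,
$$
with some $c_r>0$. Fix $Y_0\geq16$ so large that the closed horoballs
$\{Y_r\geq Y_0\}$ are pairwise disjoint and the one at $\infty$ lies in $\{y>1\}$.
They form a locally finite $\Gamma$-invariant family. The horoball at $r$ has
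Euclidean diameter $1/(c_r^2Y_0)$, so $c_r\to\infty$ along any bounded sequence of
distinct cusps.

For $g\in G$ write $Y_r(g)=Y_r(gi)$ and $Y(g)=\max(Y_0,\sup_rY_r(g))$. The sets
$\{Y\leq C\}$ are compact modulo $\Gamma$. Since $\log Y_r$ is $1$-Lipschitz for the
hyperbolic metric, we have
\begin{equation}
(1+|x|)^{-2}\leq Y_r(gN_x)/Y_r(g)\leq(1+|x|)^2 .
\label{lip}\end{equation}

Let $\chi$ be a unitary character of $\Gamma$ with $\chi(N_1)=1$, and let
$\nu\in\CC$. By an automorphic form we mean a smooth function $u$ on $\HH$ such that
\begin{equation}
u|\gamma=\chi(\gamma)u\quad(\gamma\in\Gamma),\qquad
y^2(u_{xx}+u_{yy})-ikyu_x=(\nu^2-\tfrac14)u,
\label{form}\end{equation}
and such that $\varphi(g):=(u|g)(i)$ is $O(Y(g)^A)$ for some $A\geq0$. It has the
expansion
\begin{equation}
u(z)=\sum_{n\geq1}\frac{b(n)}{\sqrt n}W(ny)e(nx)+\sum_{n\leq0}b_n^-(y)e(nx),
\qquad W(y)=W_{k/2,\nu}(4\pi y),
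\label{fourier}\end{equation}
where $W_{k/2,\nu}$ is the Whittaker function and the $b(n)$ grow at most
polynomially. These coefficients define the series \eqref{L}. \emph{We always assume
that they are not all zero.} For example, a holomorphic modular form $f$ gives
$u=y^{k/2}f$ and $\nu=(k-1)/2$, and its $n$-th coefficient is proportional to
$b(n)n^{(k-1)/2}$.

At an arbitrary cusp one has, for some $\varepsilon>0$ and uniformly in $r$,
\begin{equation}
(u|\kappa_r)(z)=u_r(y)+O(e^{-\varepsilon y}),\qquad y\geq1.
\label{const}\end{equation}
Here $y^{-1/2}u_r(y)$ belongs to the two-dimensional space $\cR$ spanned by $y^\nu$
and $y^{-\nu}$, or by $1$ and $\log y$ if $\nu=0$. Up to a factor of modulus one,
$u_r$ depends only on the orbit of $r$. Cusp forms are those with all $u_r=0$.

Now fix an open interval $J\subset(0,1)$ on which $W$ has no zeros, and put
$\cV=C_c^\infty(J)$. For $V\in\cV$ let $h_V$ be the Schwartz function with
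$\int_\RR h_V(x)e(\xi x)dx=V(\xi)/W(\xi)$, the right-hand side being zero outside
$J$. Define
$$
\Phi_V(g)=\int_\RR\varphi(gN_x)h_V(x)\,dx,\qquad V_v(\xi)=e(v\xi)V(\xi).
$$

\textbf{Lemma 1}. The function $\Phi_V$ is smooth on $G$, and
\begin{gather}
\Phi_V(\gamma g)=\chi(\gamma)\Phi_V(g),\qquad \Phi_V(gN_v)=\Phi_{V_v}(g),
\label{inv}\\
\Phi_V(N_\theta A_y)=\sum_{n\geq1}\frac{b(n)}{\sqrt n}e(n\theta)V(ny).
\label{sum}
\end{gather}
For every $g\in G$ the set $\Gamma gB$ is dense in $G$, and there are $V\in\cV$ and
$y>0$ with $\Phi_V(gA_y)\neq0$.

\smallskip
\textit{Proof}. All functions $u|g$ satisfy the same elliptic equation. Interior
estimates in a fixed disc around $i$ show that every left-invariant derivative of
$\varphi$ is $O(Y^A)$. The operator $\mathrm{Ad}(N_x)$ is polynomial in $x$, so by
\eqref{lip} we may differentiate under the integral sign. Relations \eqref{inv} follow
from the definition. Since $\varphi(N_\theta A_yN_x)=u(\theta+yx+iy)$, termwise
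integration of \eqref{fourier} gives \eqref{sum}.

The group $\Gamma$ contains the centre of $G$. Hence $\Gamma gB$ is the preimage of
the orbit $\Gamma g\infty$ under the open map $g'\mapsto g'\infty$. Every orbit of a
group of finite covolume is dense in $\RR\cup\{\infty\}$, so $\Gamma gB$ is dense. If
$\Phi_V(gA_y)=0$ for all $V$ and $y$, then by \eqref{inv} every $\Phi_V$ vanishes on
$\Gamma gB$, and therefore on $G$. By \eqref{sum} all $b(n)$ would then be zero.
\hfill$\Box$

\medskip
For a given $\theta\in\RR$ we put
$$
g_t=N_\theta A_{e^{-t}},\qquad F_V(t)=\Phi_V(g_t),\qquad
\tilde V(s)=\int_0^\infty V(x)x^{s-1}dx.
$$
The point $g_ti=\theta+ie^{-t}$ moves along the vertical geodesic ending at $\theta$.
By \eqref{sum}, the function $F_V$ vanishes for $t\leq0$, and for large $\re s$
\begin{equation}
\int_0^\infty F_V(t)e^{-st}dt=\tilde V(s)L(s+\tfrac12,\theta).
\label{mellin}\end{equation}
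The factor $\tilde V$ is entire, and $V$ can be chosen so that it does not vanish at a
prescribed point. Thus the singularities of $L(s+\frac12,\theta)$ are exactly those
which occur in the Laplace transforms \eqref{mellin}.

\section{Twists at the fixed points}

We first describe the sums \eqref{sum} inside a horoball. Fix a norm on $\cR$, and for
$\rho\in\cR$, $\lambda>0$, $v\in\RR$ put
$$
(D_\lambda\rho)(x)=\lambda^{1/2}\rho(\lambda x),\qquad
P_V(\rho,v)=\int_0^\infty\rho(x)x^{-1/2}e(vx)V(x)\,dx .
$$
Integration by parts gives, for every $M$,
\begin{equation}
|P_V(\rho,v)|\leq C_{V,M}\|\rho\|(1+|v|)^{-M}.
\label{Pdecay}\end{equation}
The next lemma isolates the main term of the Voronoi formula.

\medskip
\textbf{Lemma 2}. For each cusp $r\neq\infty$ there is $\rho_r\in\cR$ such that, if
$Y_r=Y_r(\theta+iy)\geq Y_0$, then for every $M$
\begin{equation}
\Phi_V(N_\theta A_y)=P_V(D_\lambda\rho_r,v)+O(Y_r^{-M}),\qquad
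\lambda=\frac1{c_r^2y},\quad v=\frac{\theta-r}{y}.
\label{vor}\end{equation}
The implied constant does not depend on $r,\theta,y$. Up to a factor of modulus one,
$\rho_r$ depends only on the orbit of $r$, and $\rho_r=0$ if $u_r=0$.

\smallskip
\textit{Proof}. Put $g=N_\theta A_y$, and replace $u$ by $u_r|\kappa_r^{-1}$ in the
integral defining $\Phi_V(g)$. For $|x|\leq Y_r^{1/4}$ we have
$Y_r(gN_x)\geq Y_r^{1/2}/4\geq1$, so by \eqref{const} the two integrands differ by an
exponentially small quantity. For the remaining $x$, by \eqref{lip}, both are at most
$|h_V(x)|$ times a fixed power of $Y_r(1+|x|)$. Hence the replacement changes the
integral by $O(Y_r^{-M})$.

Next, $(u_r|\kappa_r^{-1})(z)=\omega U(c_r^2(z-r))$ with $|\omega|=1$ and
$U(z)=e^{-ik\arg z}u_r(y/|z|^2)$. Put $U_s(z)=e^{-ik\arg z}(y/|z|^2)^s$. For $\xi>0$
and $\re s>1/2$ one has the classical integral \cite[3.384.9]{GR}
$$
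\int_\RR U_s(x+iy)e(-\xi x)\,dx
=C(s)\,\xi^{s-1}W_{k/2,s-1/2}(4\pi\xi y),\qquad
C(s)=\frac{e^{-\pi ik/2}\pi^s}{\Gamma(s+k/2)}.
$$
Since $c_r^2(\theta+yx+iy-r)=(v+x+i)/\lambda$, we need its consequence
$$
\int_\RR U_s\Big(\frac{v+x+i}{\lambda}\Big)h_V(x)\,dx
=C(s)\lambda^{s}\int_J\xi^{s-1}
\frac{W_{k/2,s-1/2}(4\pi\xi)}{W(\xi)}\,e(v\xi)V(\xi)\,d\xi .
$$
Both sides are entire in $s$. The Whittaker function is even in its second index.
Therefore the quotient under the integral equals $1$ at $s=\frac12\pm\nu$, and the
right-hand side becomes $P_V(D_\lambda\rho,v)$ with
$\rho(x)=C(\frac12\pm\nu)x^{\pm\nu}$. If $\nu=0$, we also differentiate at
$s=\frac12$. The derivative of the quotient vanishes there, and we obtain the same
expression with $\rho(x)=C'(\frac12)+C(\frac12)\log x$. The function $U$ is a linear
combination of the functions just considered, which proves the lemma. \hfill$\Box$

\medskip
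Take $\theta=r$ in \eqref{vor}. Then $v=0$ and $\lambda=Y_r=e^t/c_r^2$. A term
$x^{\pm\nu}$ of $\rho_r$ contributes $\tilde V(\frac12\pm\nu)\lambda^{1/2\pm\nu}$ to
$F_V(t)$, and a term $\log x$ contributes
$(\tilde V(\frac12)\log\lambda+\tilde V'(\frac12))\lambda^{1/2}$. By \eqref{mellin} we
recover the known fact that $L(s,r)$ is meromorphic in $\CC$. Its only possible poles
are $s=1\pm\nu$, and each is present exactly when a corresponding term is present in
$\rho_r$.

Let $\eta_r$ be the least \emph{non-negative} number such that $L(s,r)$ is holomorphic
for $\re s>\frac12+\eta_r$. It depends only on the orbit of $r$. The description of
the poles gives, for $\lambda\geq16$ and uniformly in $r$,
\begin{equation}
\begin{aligned}
\|D_\lambda\rho_r\|&=O(1) &&\text{if } \eta_r=0,\\
\log\|D_\lambda\rho_r\|&=\eta_r\log\lambda+O(\log\log\lambda) &&\text{if } \eta_r>0.
\end{aligned}
\label{norm}\end{equation}

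Consider now a point $\theta$ fixed by a hyperbolic element of $\Gamma$. The second
fixed point $\theta'$ is finite, because $\infty$ is a cusp. Put
$v_0=1/(\theta'-\theta)$ and $g=N_\theta\bar N_{v_0}$, so that $g0=\theta$ and
$g\infty=\theta'$. For some $\ell>0$ we have $gA_{e^{-\ell}}g^{-1}\in\Gamma$. Write
the value of $\chi$ on this element as $e^{i\alpha\ell}$, and put
$\alpha_j=\alpha+2\pi j/\ell$ for $j\in\ZZ$. The smooth function
$Q(t,v)=\Phi_V(gA_{e^{-t}}\bar N_v)$ satisfies
$Q(t+\ell,v)=e^{i\alpha\ell}Q(t,v)$. By \eqref{comm} and Taylor's formula,
$$
F_V(t)=Q(t,-v_0e^{-t})=\sum_{m=0}^{M-1}e^{-mt}Q_m(t)+O(e^{-Mt}),\qquad t\geq0,
$$
where $Q_m(t+\ell)=e^{i\alpha\ell}Q_m(t)$ and $Q_0(t)=\Phi_V(gA_{e^{-t}})$. The
Laplace transform of the $m$-th term equals
$$
\big(1-e^{(i\alpha-s-m)\ell}\big)^{-1}\int_0^\ell Q_m(t)e^{-(s+m)t}dt .
$$
Hence $L(s,\theta)$ is meromorphic in $\CC$, with at most simple poles at the points
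$\frac12-m+i\alpha_j$.

Let $R_j$ be its residue at $\frac12+i\alpha_j$. We claim that infinitely many $R_j$
are non-zero. By \eqref{mellin}, the Fourier coefficients of $Q_0$ are
$R_j\tilde V(i\alpha_j)$. If only finitely many $R_j$ were non-zero, then
$$
\Phi_V(gA_yN_x)=\sum_jR_jy^{-i\alpha_j}\widetilde{V_x}(i\alpha_j)
$$
would tend to zero as $|x|\to\infty$, uniformly in $y$. By Lemma 1, any
$g'\notin\Gamma gB$ is a limit of points $\gamma_lgA_{y_l}N_{x_l}$ with
$\gamma_l\in\Gamma$, and we may take $1\leq y_l\leq e^\ell$. Here $|x_l|\to\infty$,
since otherwise the discreteness of $\Gamma$ would give $g'\in\Gamma gB$. Thus every
$\Phi_V$ would vanish outside the null set $\Gamma gB$, hence everywhere,
contrary to Lemma 1. We have proved the following statement.

\medskip
\textbf{Theorem 3}. If $\theta$ is a cusp, then $L(s,\theta)$ is meromorphic in $\CC$
with at most two poles. If $\theta$ is a hyperbolic fixed point, then $L(s,\theta)$ is
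meromorphic in $\CC$, its poles are simple and lie among the points
$\frac12-m+i\alpha_j$ with $m\in\ZZ_{\geq0}$, $j\in\ZZ$, and infinitely many of them
lie on the line $\re s=\frac12$.

\medskip
Continuation at hyperbolic points is the phenomenon found in \cite{Vo,KP1}. We have
included a proof in order to have it in the generality needed here. The rest of the
paper is devoted to the converse.

\section{The natural boundary for bounded sums}

We need two facts of Fourier analysis. For a bounded function $f$ on $\RR$, the
transform $\hat f(\xi)=\int f(t)e^{-i\xi t}dt$ is understood as a distribution.

\medskip
\textbf{Lemma 4}. Let $F$ be continuous on $\RR$, zero for $t\leq0$, and
$O(e^{\varepsilon t})$ for every $\varepsilon>0$. Suppose that its Laplace transform
$\Lambda(s)$ continues holomorphically to a neighbourhood of the square
$|\re s|\leq2d$, $|\im s-\xi_0|\leq2d$, where $0<d<1$. Put
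$$
I=(\xi_0-d,\xi_0+d),\qquad G_T(t)=F(t)e^{-(t-T)^2/4T}.
$$
Let $T_l\to\infty$, $t_l\in\RR$ and $M_l\geq e^{-o(T_l)}$. If the functions
$G_{T_l}(t_l+t)/M_l$ are uniformly bounded and converge pointwise to $f(t)$, then
$\hat f=0$ on $I$.

\smallskip
\textit{Proof}. Take $\varepsilon=d^2/4$. Writing the Gaussian as an inverse Laplace
transform, we obtain
$$
\hat G_T(\xi)=-i\sqrt{T/\pi}\int_{\re w=\varepsilon}\Lambda(i\xi+w)e^{T(w^2+w)}dw .
$$
For $\xi\in I$ move the part $|\im w|\leq d$ of the contour to $\re w=-\varepsilon$,
adding two horizontal segments. The function $\Lambda(i\xi+w)$ is bounded on the new
contour, uniformly in $\xi$. On the moved part $\re(w^2+w)\leq-\varepsilon/2$. On the
rest $|\im w|\geq d$ and $\re(w^2+w)\leq-(\im w)^2/2$. Therefore
$\hat G_T=O(e^{-cT})$ on $I$ for some $c>0$. The Fourier transforms of the functions
$G_{T_l}(t_l+t)/M_l$ thus tend to zero uniformly on $I$. By dominated convergence they
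also tend to $\hat f$ as tempered distributions. \hfill$\Box$

\medskip
\textbf{Lemma 5}. Let $f$ be bounded and continuous, and let $f(t)=O(e^{t})$ as
$t\to-\infty$. If $\hat f$ vanishes on an interval, then $f=0$.

\smallskip
\textit{Proof}. Let $\psi\neq0$ be a Schwartz function whose Fourier transform is
supported in a sufficiently small neighbourhood of zero. Then $\widehat{f\psi}$ still
vanishes on an interval. The function $\int_\RR f(t)\psi(t)e^{-st}dt$ is holomorphic
for $0<\re s<1$, continuous up to the imaginary axis, and zero on a segment of that
axis. By the reflection principle it vanishes identically, so $f\psi=0$. The function
$\psi$ is entire and has isolated zeros, whence $f=0$. \hfill$\Box$

\medskip
From now until the end of Section 5, \emph{$\theta$ is neither a cusp nor a hyperbolic
fixed point}. In other words, only central elements of $\Gamma$ fix $\theta$. We call
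$g\in G$ a limit point if $\gamma_lg_{t_l}\to g$ for some $\gamma_l\in\Gamma$ and
$t_l\to\infty$.

\medskip
\textbf{Lemma 6}. If $Y(g_t)$ is unbounded for $t\geq0$, then there is a limit point
$g$ such that $g\infty$ is a cusp. If it is bounded, then there is $g\in G$ such that
both $g$ and $gN_1$ are limit points.

\smallskip
\textit{Proof}. Since $\theta$ is not a cusp, the point $g_ti$ leaves every horoball
which it enters. In the first case there is thus a sequence of visits to horoballs
whose durations tend to infinity. Let $t_l$ be the moments at which these visits end.
Then $Y(g_{t_l})=Y_0$, so $\gamma_lg_{t_l}\to g$ along a subsequence. For a fixed
$y\geq1$ and large $l$, the point $\gamma_lg_{t_l}A_yi$ lies in a horoball. Hence the
ray $\{gA_yi:y\geq1\}$ lies in the union of the horoballs. Being connected, it lies in
one of them, and its endpoint $g\infty$ is the corresponding cusp.

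In the second case choose $t_l$ so that $t_{l+1}-t_l\to\infty$ and $\Gamma g_{t_l}$
converges in $\Gamma\backslash G$. Then
\begin{equation}
\gamma_lg_{t_{l+1}}=g_{t_l}N_{x_l}\bar N_{v_l}A_{y_l},\qquad
\gamma_l\in\Gamma,\quad x_l,v_l\to0,\quad y_l\to1.
\label{return}\end{equation}
For large $l$ the element $\gamma_l$ is not central, because the distance between
$g_{t_l}i$ and $g_{t_{l+1}}i$ tends to infinity. If $x_l=0$, then applying both sides
of \eqref{return} to the boundary point $0$ gives $\gamma_l\theta=\theta$, which is
excluded. So $x_l\neq0$. Multiplying \eqref{return} on the right by $A_{|x_l|}$ and
using \eqref{comm}, we find
$$
\gamma_lg_{t_{l+1}+\tau_l}=g_{t_l+\tau_l}N_{\pm1}\bar N_{v_l|x_l|}A_{y_l},
\qquad \tau_l=-\log|x_l|\to\infty .
$$
Pass to a subsequence along which the sign is constant and $\Gamma g_{t_l+\tau_l}$
converges. We obtain limit points $g$ and $gN_{\pm1}$. For the lower sign we exchange
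their roles. \hfill$\Box$

\medskip
Assume in the rest of this section that all the functions $F_V$, $V\in\cV$, are
bounded. By \eqref{mellin}, $L(s,\theta)$ is then holomorphic for $\re s>\frac12$.
Suppose that it continues meromorphically across some point of the line
$\re s=\frac12$. It is then holomorphic near some point $\frac12+i\xi_0$, and we shall
derive a contradiction.

For a limit point $g=\lim\gamma_lg_{t_l}$ put $f_{g,V}(t)=\Phi_V(gA_{e^{-t}})$. We have
$$
f_{g,V}(t)=\lim_{l\to\infty}\chi(\gamma_l)F_V(t_l+t),
$$
and we may assume that $\chi(\gamma_l)$ converges. Apply Lemma 4 with $T_l=t_l$ and
$M_l=1$. It shows that the bounded functions $f_{g,V}$ satisfy
\begin{equation}
\hat f_{g,V}=0\quad\text{on } I,
\label{gap}\end{equation}
with one interval $I$ for all limit points $g$ and all $V\in\cV$.

Let $g$ be the point given by Lemma 6. We claim that there are $p>0$ and $\omega$ with
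$|\omega|=1$ such that
\begin{equation}
\Phi_V(gN_pA_y)=\omega\,\Phi_V(gA_y)\qquad\text{for all } V\in\cV,\ y>0.
\label{per}\end{equation}
If $g\infty$ is a cusp, then $gN_pg^{-1}\in\Gamma$ for some $p>0$, and \eqref{per}
follows from \eqref{inv}. In the other case all points $gA_y$ lie in a set which is
compact modulo $\Gamma$. Since $\Phi_V$ is smooth,
$$
\Phi_V(gN_1A_y)-\Phi_V(gA_y)=\Phi_V(gA_yN_{1/y})-\Phi_V(gA_y)=O(1/y),
\qquad y\to\infty.
$$
By \eqref{gap} and Lemma 5 the difference $f_{gN_1,V}-f_{g,V}$ vanishes. This is
\eqref{per} with $p=\omega=1$.

Now fix $V$ and $y$, and consider
$$
R(x)=\Phi_V(gN_xA_y)=\int_\RR\varphi(gA_yN_{x'})\,h_V(x'-x/y)\,dx'.
$$
Up to a dilation, this is the convolution of a tempered function with a Schwartz
function. By the definition of $h_V$, its spectrum contains only frequencies
$e(\xi x)$ with $y\xi\in\operatorname{supp}V\subset(0,1)$. On the other hand,
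\eqref{per} applied to $V_{x/y}$ gives $R(x+p)=\omega R(x)$. Hence the spectrum lies
in the set where $e(p\xi)=\omega$. For large $y$ this set does not meet $(0,1/y)$, so
that $R=0$.

We conclude that $f_{g,V}(t)=0$ for all sufficiently negative $t$. By \eqref{gap} and
Lemma 5, $f_{g,V}$ vanishes identically for every $V\in\cV$. This contradicts Lemma 1,
and we obtain the following theorem.

\medskip
\textbf{Theorem 7}. Let $\theta$ be neither a cusp nor a hyperbolic fixed point, and
let all the functions $F_V$, $V\in\cV$, be bounded. Then $L(s,\theta)$ is holomorphic
for $\re s>\frac12$ and has no meromorphic continuation across any point of the line
$\re s=\frac12$.

\section{The general case}

We now drop the boundedness assumption. For a cusp $r\neq\infty$ put
$$
t_r=-\log|\theta-r|,\qquad H_r=\frac{1}{c_r^2|\theta-r|},
\qquad\text{so that}\qquad Y_r(g_t)=\frac{H_r}{2\cosh(t-t_r)}.
$$
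The position of the natural boundary will be given by the number
\begin{equation}
\eta=\eta(\theta):=\limsup_{r\to\theta}\ \eta_r
\max\Big(0,\,1-\frac{2\log c_r}{\log(1/|\theta-r|)}\Big)
=\limsup_{r\to\theta}\ \eta_r\frac{\log^+H_r}{t_r},
\label{eta}\end{equation}
where $r$ runs over the cusps. Since $c_r\to\infty$, we have
$0\leq\eta\leq\max_r\eta_r$.

Let $\cC$ be the set of cusps $r\neq\infty$ with $\eta_r>0$ and $H_r\geq2Y_0$. For
$r\in\cC$ the point $g_{t_r}i$ lies in the horoball at $r$. By local finiteness, only
finitely many $r\in\cC$ have $t_r$ below a given bound. In \eqref{vor} one has
$\lambda=Y_r(1+v^2)$. It follows from \eqref{Pdecay}, \eqref{vor} and \eqref{norm}
that $F_V(t)=O(1)$ outside the horoballs at the cusps $r\in\cC$, and that inside such
a horoball
$$
F_V(t)=O\big(Y_r(g_t)^{\eta_r+\varepsilon}\big).
$$
For all but finitely many $r\in\cC$ we have $0<\log H_r\leq t_r$, and then
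$$
\log Y_r(g_t)\leq\log H_r-|t-t_r|\leq t\,\frac{\log H_r}{t_r}.
$$
Therefore $F_V(t)=O(e^{(\eta+\varepsilon)t})$ for every $\varepsilon>0$, and
$L(s,\theta)$ is holomorphic for $\re s>\frac12+\eta$.

If $H_r$ is bounded on $\cC$, then $\eta=0$, all $F_V$ are bounded, and Theorem 7
applies. Suppose therefore that $H_r$ is unbounded on $\cC$, and put
$m_r=\|D_{H_r}\rho_r\|$. By \eqref{norm} and \eqref{eta},
\begin{equation}
m_r\leq C_\varepsilon e^{(\eta+\varepsilon)t_r},\qquad r\in\cC,
\label{mupper}\end{equation}
and there is a sequence of cusps in $\cC$ along which
\begin{equation}
m_r\to\infty,\qquad \frac{\log m_r}{t_r}\to\eta .
\label{mseq}\end{equation}
Indeed, for $\eta>0$ we take a sequence attaining the upper limit in \eqref{eta}, and
for $\eta=0$ any sequence with $H_r\to\infty$.

It is convenient to localize the contribution of each cusp. Put $K=\eta+2$, fix an
integer $j_0\geq K+1+|\nu|$, and let $\cV_0$ be the space of all $V\in\cV$ such that
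\begin{equation}
\int_0^\infty\rho(x)x^{j-1/2}V(x)\,dx=0,\qquad \rho\in\cR,\quad 0\leq j<j_0 .
\label{moments}\end{equation}
For such $V$ we have $P_V(\rho,v)=O(\|\rho\||v|^{j_0})$. The operator $D_{e^t}$ has
norm $O(e^{(1+|\nu|)|t|})$. Together with \eqref{Pdecay}, this gives
\begin{equation}
\Psi^\pm_{V}(\rho,t):=P_V(D_{e^t}\rho,\pm e^t)=O(\|\rho\|e^{-K|t|}),
\qquad V\in\cV_0,\quad t\in\RR.
\label{psi}\end{equation}
Inside the horoball at $r\in\cC$, formula \eqref{vor} becomes
\begin{equation}
F_V(t)=\Psi_V^\pm(D_{H_r}\rho_r,\,t-t_r)+O(1),
\label{bump}\end{equation}
where the sign is that of $\theta-r$. Hence, for $V\in\cV_0$,
\begin{equation}
|F_V(t)|\leq C_VE(t),\qquad
E(t):=\max\Big(1,\ \max_{r\in\cC}m_re^{-K|t-t_r|}\Big).
\label{env}\end{equation}
By \eqref{mupper} the inner maximum is attained, the function $E$ is continuous, and
$E(t)=O(e^{(\eta+\varepsilon)t})$ for $t\geq0$.

Next we select the cusps which dominate their neighbours. Let $T$ run through the
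numbers $t_r$ of the sequence \eqref{mseq}, and put
$$
w_T(t)=e^{-\eta t-(t-T)^2/4T},\qquad M_T=\max_{t\geq0}E(t)w_T(t).
$$
Then $M_T\geq E(T)e^{-\eta T}\geq e^{-o(T)}$. Let the maximum be attained at $t^*$.
Comparison with the upper bound for $E$ gives
$(t^*-T)^2/4T\leq\varepsilon t^*+o(T)$ for every $\varepsilon>0$, that is,
$t^*=T+o(T)$. Moreover,
$$
E(t^*)\geq M_Te^{\eta t^*}\to\infty .
$$
For $\eta>0$ this is clear, and for $\eta=0$ it follows from $M_T\geq E(T)\to\infty$.

For large $T$ we thus have $E(t^*)=m_re^{-K|t^*-t_r|}$ with some $r=r(T)\in\cC$. The
function $m_re^{-K|t-t_r|}w_T(t)$ has a local maximum at $t^*$, while the logarithmic
derivative of $w_T$ at this point is $-\eta+o(1)$. Since $K>\eta$, this forces
$t^*=t_r$. Consequently
$$
M_T=m_rw_T(t_r),\qquad t_r=T+o(T),\qquad m_r\to\infty,\qquad H_r\to\infty .
$$

Pass to a subsequence along which the sign of $\theta-r$ is constant and the unit
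vectors $D_{H_r}\rho_r/m_r$ converge to some $\rho\neq0$. None of these choices
depends on $V$. Let $V\in\cV_0$. For a fixed $t$ and large $T$ the point $g_{t_r+t}i$
lies in the horoball at $r$, so that \eqref{bump} yields
$$
\frac{F_V(t_r+t)\,w_T(t_r+t)}{M_T}\longrightarrow e^{-\eta t}\Psi_V^\pm(\rho,t).
$$
By \eqref{env} the left-hand side is bounded by $C_V$ on the whole real line.

Suppose that $L(s,\theta)$ continues meromorphically across a point of the line
$\re s=\frac12+\eta$. Then Lemma 4 applies to $F(t)=F_V(t)e^{-\eta t}$, and the Fourier
transform of the limit function vanishes on an interval. By \eqref{psi} this function
is $O(e^{-2|t|})$, so it is zero by Lemma 5. Setting $t=0$, we find
$$
\int_0^\infty\rho(x)x^{-1/2}e(\pm x)V(x)\,dx=0\qquad\text{for all } V\in\cV_0 .
$$
This functional is therefore a linear combination of the functionals \eqref{moments}.
In other words, on $J$ we have
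$$
\rho(x)e(\pm x)=\sum_{j=0}^{j_0-1}x^j\rho^{(j)}(x),\qquad \rho^{(j)}\in\cR .
$$
Continue this identity analytically to the ray $x=\mp ie^\tau$, $\tau\to\infty$. There
$e(\pm x)=\exp(2\pi e^\tau)$, while the right-hand side is $O(e^{C\tau})$. Hence
$\rho(\mp ie^\tau)$ decays faster than any exponential of $\tau$. But it is a non-zero
solution of the equation $f''=\nu^2f$, and we have a contradiction. Together with
Theorem 3, this proves our main result.

\medskip
\textbf{Theorem 8}. Let $u$ be an automorphic form \eqref{form} whose coefficients
$b(n)$, $n\geq1$, are not all zero. Let $\theta\in\RR$ be neither a cusp nor a
hyperbolic fixed point of $\Gamma$, and define $\eta(\theta)$ by \eqref{eta}. Then
$L(s,\theta)$ continues holomorphically to the half-plane
$$
\re s>\tfrac12+\eta(\theta),
$$
and it has no meromorphic continuation across any point of the boundary line. In
particular, for real $\theta$ the series $L(s,\theta)$ is meromorphic in $\CC$ if and
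only if $\theta$ is a cusp or a hyperbolic fixed point.

\medskip
Our argument depends on the fact that the sums \eqref{sum} are the values of a single
automorphic function along a geodesic. We know no such interpretation for linear twists
of $L$-functions of degree three or more, for example $\zeta(s)^3$, and the
corresponding question for them is not settled here.

\section{Special cases}

Let $\Gamma$ now correspond to a subgroup of finite index in the modular group. Its
finite cusps are the rational numbers $p/q$, written in lowest terms, and
$c_{p/q}\asymp q$. By Pell's equation, its hyperbolic fixed points are all the real
quadratic irrationals. Thus Theorem 8 applies to every real number which is not
algebraic of degree at most two. Denote by
\begin{equation}
\mu(\theta)=\limsup_{p/q\to\theta}\frac{-\log|\theta-p/q|}{\log q}\in[2,\infty]
\label{mu}\end{equation}
the irrationality exponent. If $\eta_r$ takes the same value $\eta_0$ at all cusps,
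then \eqref{eta} reduces to $\eta(\theta)=\eta_0(1-2/\mu(\theta))$.

\medskip
$\bullet$ \, Cusp forms. Here all $\rho_r$ vanish, and $\eta(\theta)=0$. For a
holomorphic or Maass cusp form, $L(s,\theta)$ is therefore entire if $\theta$ is
rational, and meromorphic with infinitely many poles if $\theta$ is a quadratic
irrational. In all other cases the critical line is its natural boundary. For example,
$$
\sum_{n=1}^\infty\frac{\tau(n)e(n\theta)}{n^s}
$$
converges for $\re s>6$ by \cite{Wi}. For $\theta=\sqrt[3]2$ or $\theta=\pi$ it cannot
be continued across any point of the line $\re s=6$.

\medskip
$\bullet$ \, The Estermann series:
$$
\sum_{n=1}^\infty\frac{d(n)e(n\theta)}{n^s}.
$$
It corresponds to the derivative of the real-analytic Eisenstein series for
$SL_2(\ZZ)$ at the centre of symmetry, with $k=\nu=0$. All cusps are equivalent and
$L(s,0)=\zeta(s)^2$, so $\eta_r=\frac12$. For every non-quadratic irrational $\theta$
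the natural boundary is the line
$$
\re s=1-\frac1{\mu(\theta)} .
$$
This is the critical line for almost all $\theta$ and, by Roth's theorem, for all
algebraic $\theta$ of degree at least three. For Liouville numbers it is the line
$\re s=1$. In the same way, the holomorphic Eisenstein series of even weight $k\geq4$
has $\eta_r=k/2$, and $\sum\sigma_{k-1}(n)e(n\theta)n^{-s}$ has the natural boundary
$\re s=k(1-1/\mu(\theta))$.

\medskip
$\bullet$ \, The series of quadratic Weyl sums:
$$
Z(s,\theta)=\sum_{n=1}^\infty\frac{e(n^2\theta)}{n^s}.
$$
Its study goes back to Hardy and Littlewood \cite{HL1} and to Cooper \cite{Co}. We
have not been able to consult the latter paper, which may contain particular cases of
this example. Take the form $u=y^{1/4}\sum_{n\in\ZZ}e(n^2z)$ of weight $\frac12$ for
$\Gamma_0(4)$. Then $L(s,\theta)$ is proportional to $Z(2s-\frac12,\theta)$. The only
possible pole of $Z(s,p/q)$ is $s=1$, with residue $q^{-1}\sum_{n=1}^qe(n^2p/q)$. This
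Gauss sum vanishes exactly when $q\equiv2\pmod4$. Hence $\eta_{p/q}=0$ for such $q$,
and $\eta_{p/q}=\frac14$ otherwise.

Let $\mu^*(\theta)$ be the upper limit \eqref{mu} taken over the fractions with
$q\not\equiv2\pmod4$. One of any two consecutive convergents has an odd denominator, so
$\mu^*(\theta)\geq2$. We conclude that $Z(s,\theta)$ is meromorphic in the plane if
and only if $\theta$ is rational or a quadratic irrational. For every other real
$\theta$ its natural boundary is the line
$$
\re s=1-\frac1{\mu^*(\theta)} .
$$

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Sur les s\'eries de Dirichlet}, Ann. Sci. \'Ecole Norm.
Sup. (3) \textbf{66} (1949), 263--310.

\bibitem{BDL} S. Bettin, S. Drappeau and J. Lee, \emph{Central values of additive
twists of automorphic $L$-series}, arXiv:2610.42008.

\bibitem{BS} J. Breuer and B. Simon, \emph{Natural boundaries and spectral theory},
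Adv. Math. \textbf{226} (2011), 4902--4920.

\bibitem{Br} R. W. Bruggeman, \emph{Families of Automorphic Forms}, Birkh\"auser,
Basel, 1994.

\bibitem{BW} B. F. Bryant and P. Walters, \emph{Asymptotic properties of expansive
homeomorphisms}, Math. Systems Theory \textbf{3} (1969), 60--66.

\bibitem{Co} R. Cooper, \emph{The behaviour of certain series associated with limiting
cases of elliptic theta-functions}, Proc. London Math. Soc. (2) \textbf{27} (1928),
410--426.

\bibitem{Es} T. Estermann, \emph{On the representations of a number as the sum of two
products}, Proc. London Math. Soc. (2) \textbf{31} (1930), 123--133.

\bibitem{GR} I. S. Gradshteyn and I. M. Ryzhik, \emph{Table of Integrals, Series, and
Products}, 7th ed., Academic Press, 2007.

\bibitem{HL1} G. H. Hardy and J. E. Littlewood, \emph{Some problems of Diophantine
approximation, II}, Acta Math. \textbf{37} (1914), 193--238.

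\bibitem{HL2} G. H. Hardy and J. E. Littlewood, \emph{Some problems of Diophantine
approximation: the lattice-points of a right-angled triangle (second memoir)}, Abh.
Math. Sem. Univ. Hamburg \textbf{1} (1922), 211--248.

\bibitem{HL3} G. H. Hardy and J. E. Littlewood, \emph{Some problems of Diophantine
approximation: the analytic character of the sum of a Dirichlet's series considered by
Hecke}, Abh. Math. Sem. Univ. Hamburg \textbf{3} (1924), 57--68.

\bibitem{He} E. Hecke, \emph{\"Uber analytische Funktionen und die Verteilung von
Zahlen mod. eins}, Abh. Math. Sem. Univ. Hamburg \textbf{1} (1922), 54--76.

\bibitem{Iw} H. Iwaniec, \emph{Spectral Methods of Automorphic Forms}, 2nd ed., Amer.
Math. Soc., Providence, 2002.

\bibitem{KP1} J. Kaczorowski and A. Perelli, \emph{Linear twists of $L$-functions of
degree 2 from the Selberg class}, Math. Notes \textbf{88} (2010), 360--364.

\bibitem{KP2} J. Kaczorowski and A. Perelli, \emph{Twists, Euler products and a
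converse theorem for $L$-functions of degree 2}, Ann. Sc. Norm. Super. Pisa Cl. Sci.
(5) \textbf{14} (2015), 441--480.

\bibitem{Ma} J. Marklof, \emph{Limit theorems for theta sums}, Duke Math. J.
\textbf{97} (1999), 127--153.

\bibitem{MS} S. D. Miller and W. Schmid, \emph{The highly oscillatory behavior of
automorphic distributions for $SL(2)$}, Lett. Math. Phys. \textbf{69} (2004),
265--286.

\bibitem{Vo} S. M. Voronin, \emph{On the analytic continuation of certain Dirichlet
series}, Proc. Steklov Inst. Math. \textbf{157} (1983), 25--30.

\bibitem{Wi} J. R. Wilton, \emph{A note on Ramanujan's arithmetical function
$\tau(n)$}, Proc. Cambridge Philos. Soc. \textbf{25} (1929), 121--129.

\end{thebibliography}

\end{document}
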